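\documentclass[11pt,reqno]{amsart}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}

\title[Blowup for wave maps into a generic target]{On the existence of blowup for wave maps into a generic target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study wave maps from $\R^{1,d}$ into targets without symmetry. Every closed manifold of dimension at least two carries an open and dense set of metrics for which some smooth, compactly supported data blow up in finite time, in all dimensions $d\geq 6$. The same holds for every closed target of positive curvature and, already for $d\geq 5$, for every closed target of negative curvature.
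\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $(N,h)$ be a complete Riemannian manifold of dimension $m+1\geq 2$. A map $U$ from Minkowski space $\R^{1,d}$ to $N$ is a wave map if, in local coordinates on $N$,
\begin{equation}\label{Eq:WM}
\mc T(U):=\Box U+\Gamma(U)(\p^\alpha U,\p_\alpha U)=0,\qquad \Box=-\p_t^2+\Delta,
\end{equation}
where $\Gamma$ denotes the Christoffel symbols of $h$. We call Cauchy data compactly supported if, outside a compact set, the map is constant and its velocity vanishes. Smooth data of this kind have a unique smooth local evolution. We say that $N$ \emph{admits blowup in dimension $d$} if one of these evolutions has finite forward lifespan. The basic problem is to decide which targets do.

In the energy-critical dimension $d=2$ a singularity requires a nontrivial harmonic sphere in the target \cite{SteTat10}, so that negative curvature implies global regularity, see also \cite{KriSch12}. For the sphere, blowup was established in \cite{KST08,RodSte10,RapRod12}. In the supercritical dimensions $d\geq3$ one has a collection of examples. Self-similar solutions exist for spheres and other rotationally symmetric targets \cite{Sha88,ShaTah94,CST98,BizBie15}, and they persist under small rotationally symmetric perturbations of the round metric \cite{DSW25}. See \cite{Glo25,DonMos26} for their stability and \cite{GIN18} for blowup that is not self-similar.

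The sign of the curvature was long expected to decide the matter. However, Cazenave, Shatah and Tahvildar-Zadeh \cite{CST98} found a negatively curved target with blowup for $d=7$. Donninger and Glogi\'c \cite{DonGlo19} constructed such targets for all $d\geq8$ and proved stability of the blowup for $d=9$, and Wei \cite{Wei26} recently reached $d=6$. In these works the metric is designed together with the solution. Moreover, all the supercritical solutions just mentioned come from the corotational ansatz, which is unavailable for a target without isometries. They therefore leave open whether blowup is a feature of special targets or the rule. For the related question about defocusing wave equations we refer to \cite{Tao16,CIP26,SWZ26}.

In this paper we show that for $d\geq6$ blowup is the rule. The target is given in advance and needs no symmetry. Our only assumption concerns the average of its curvature along a single geodesic.

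\subsection{Geodesic solutions}
Throughout we assume that $N$ has \emph{bounded geometry}, by which we mean that the curvature tensor and each of its covariant derivatives are bounded. Let $\gamma:\R\to N$ be a geodesic of unit speed and $e_1,\dots,e_m$ a parallel orthonormal frame of its normal bundle. The Jacobi operator of $\gamma$ is the symmetric matrix
\[
K_{ab}(s)=h\big(R(e_a,\gamma')\gamma',e_b\big),
\]
whose diagonal entries are sectional curvatures. For small $\rho_0$ the map $(s,\psi)\mapsto\exp_{\gamma(s)}(\psi^ae_a(s))$ is a local diffeomorphism on $\R\times\{|\psi|<\rho_0\}$. We work in these Fermi coordinates. The metric, its inverse and all their derivatives are bounded, and
\[
h_{00}=1-\langle K(s)\psi,\psi\rangle+O(|\psi|^3),\qquad h_{0a}=O(|\psi|^2),\qquad h_{ab}=\delta_{ab}+O(|\psi|^2).
\]
Hence $\Gamma=O(|\psi|)$ and
\begin{equation}\label{Eq:Gamma}
\Gamma^a_{00}=(K\psi)^a+O(|\psi|^2),\qquad \Gamma^0_{0a}=-(K\psi)^a+O(|\psi|^2),\qquad \Gamma^0_{00}=O(|\psi|^2).
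\end{equation}

If $\Box\phi=0$, then $(\phi,0)$ is a wave map. The stability of such solutions was studied in \cite{Sid89,AbbChe}. A small normal perturbation obeys
\begin{equation}\label{Eq:Jacobi}
\Box\psi+(\p^\alpha\phi\,\p_\alpha\phi)K(\phi)\psi=0.
\end{equation}
The sign of the mass term in Eq.~\eqref{Eq:Jacobi} depends on whether $\p\phi$ is timelike or spacelike. Thus both signs occur, whatever the sign of the curvature. Our construction rests on this observation.

\section{Existence of blowup for a generic target manifold}

\noindent Suppose that $\gamma$ is closed, with period $s_0$. Then $K(s+s_0)=O^{-1}K(s)O$, where the orthogonal matrix $O$ is the holonomy. With the complex spectral projections $\Pi_i$ of $O$ we define the mean Jacobi operator
\begin{equation}\label{Def:Kbar}
\bar K:=\sum_i\Pi_i\Big(\frac1{s_0}\int_0^{s_0}K(s)\,ds\Big)\Pi_i .
\end{equation}
Summing geometric series shows that $\int_0^s(K-\bar K)$ is bounded in $s$. In particular, $\bar K$ is the long-time average of $K$. We consider two conditions on a geodesic $\gamma$.
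\begin{enumerate}
\item[(I)] There are $s_0,c>0$ such that $\int_s^{s+s_0}K\leq -c\,\mathrm{Id}$ for all $s\in\R$.
\item[(II)] The geodesic is closed and $\bar K$ is invertible.
\end{enumerate}
If all sectional curvatures are at most $-c<0$, every geodesic satisfies (I). If they are positive, every closed geodesic satisfies (II), and a closed manifold always has a closed geodesic by the Lyusternik--Fet theorem \cite{Kli78}. Condition (II) is also generic.

\begin{proposition}\label{Prop:Generic}
On a closed manifold of dimension at least two, the metrics that have a geodesic with property {\rm(II)} contain a set which is open and dense in the $C^\infty$ topology.
\end{proposition}

\noindent The short proof is given in Appendix \ref{Sec:App}. In the next section we show that (I) implies blowup for $d\geq5$ and that (II) implies blowup for $d\geq6$. This gives the following result.

\begin{theorem}\label{Th:Targets}
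Let $N$ be a manifold of dimension at least two.
\begin{enumerate}[i)]
\item If $N$ is closed, there is an open and dense set of smooth metrics $h$ such that $(N,h)$ admits blowup in every dimension $d\geq6$.
\item If $(N,h)$ is closed and has positive sectional curvature, it admits blowup in every dimension $d\geq6$.
\item If $(N,h)$ is complete, of bounded geometry, and has sectional curvatures at most $-c<0$, it admits blowup in every dimension $d\geq5$.
\end{enumerate}
\end{theorem}

\begin{remark}
One may conjecture that every target which is not flat admits blowup for all $d\geq3$. We do not prove this. Our method does not reach $d=3,4$, nor $d=5$ under (II) alone, and it does not treat closed geodesics for which $\bar K$ has a kernel.
\end{remark}

\section{Construction of blowup}

\noindent We fix a geodesic that satisfies (I) or (II). If $\bar K$ is negative definite, then (I) holds. In case (II) we may therefore assume that the largest eigenvalue $k_*$ of $\bar K$ is positive. In both cases
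\begin{equation}\label{Eq:Ksplit}
K=\tilde K+B',
\end{equation}
where $B$ is bounded together with all its derivatives. In case (II) we take $\tilde K=\bar K$. In case (I) we take $\tilde K(s)=s_0^{-1}\int_s^{s+s_0}K$, which is uniformly negative definite, and $B(s)=-\int_0^{s_0}(1-s'/s_0)K(s+s')\,ds'$. We set $n=5$ in case (I) and $n=6$ in case (II).

\subsection{Main result}
The singularity is constructed in the truncated cone
\[
\mc C_T:=\{(t,X)\in\R\times\R^n:-T\leq t<0,\ |X|\leq -t\}.
\]

\begin{theorem}\label{Th:Main}
There exist $T,c>0$, a wave map $U:\mc C_T\to N$ which is smooth up to the boundary, and points $(t_j,X_j)\in\mc C_T$ with $t_j\to0$ such that
\begin{equation}\label{Eq:Rate}
|\p U(t_j,X_j)|\geq|t_j|^{-1-c}.
\end{equation}
The target $N$ admits blowup in every dimension $d\geq n$.
\end{theorem}

\begin{remark}
The rate \eqref{Eq:Rate} is faster than self-similar. We make no claim about stability. When the data are extended beyond the base of the cone, an earlier singularity outside $\mc C_T$ is not excluded.
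\end{remark}

\subsection{Outline of the proof}
We start from a geodesic solution $(\phi,0)$ of large amplitude $A$, with $\phi$ radial in four space variables. We look at a point on an incoming light ray where the squared mass in Eq.~\eqref{Eq:Jacobi} changes from negative to positive. In case (II) we first shift the squared mass by oscillating in a fifth variable. Before this point the group velocity of a normal wave exceeds the speed of light, and afterwards it is smaller. A normal wave can therefore enter the backward cone and leave it again. Up to errors $O(A^{-\infty})$ it is confined to a small zone inside the cone.

Its quadratic interaction leaves behind a thin incoming wave that is tangent to $\gamma$. This wave focuses and becomes a new geodesic solution, of amplitude $A^{1+\vt}$ and on a much smaller scale. Repeating the step gives a singular approximate solution whose error vanishes to infinite order at the tip of the cone.

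The linearized equation allows growth like $e^{cA}$, so the error cannot be removed by solving a Cauchy problem. Instead we use that the approximate solution does not depend on the last coordinate $x_n$. A virial identity in $x_n$ is insensitive to the potential and gives a solvability estimate with only polynomial loss. An iteration with smoothing then yields an exact solution.

Several tools are borrowed. Correcting an accurate approximate blowup solution is a familiar strategy, see e.g.~\cite{KST08}. Blowup through an infinite sequence of ever finer layers appears in fluid dynamics in the work of C\'ordoba and Mart\'inez-Zoroa \cite{CorMar}, see also \cite{Zhe26} for a construction without forcing. Solving an equation by means of an estimate for its adjoint is classical \cite{Hor85}, and the final iteration is of Nash--Moser type \cite{Mos66}.

\subsection{Notation}
We write $X=(x,x_5,\dots,x_n)$ with $x\in\R^4$, and
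\[
r=|x|,\qquad u=t-r,\qquad v=t+r.
\]
A function is radial if it depends on $(t,r)$ only. By $\p^k$ we mean Cartesian space-time derivatives of order $k$. We fix $\vt=\frac1{100}$ and put $\langle w\rangle=(1+w^2)^{1/2}$. A constant is \emph{structural} if it depends only on $N$ and $\gamma$. Constants implied by $\lesssim$ and $\simeq$ may also depend on the order of differentiation and on the numbers $c_0,C_k$ introduced below, but not on $A$ or on the particular wave $\phi$. The symbol $o(1)$ refers to $A\to\infty$, with the same uniformity.

For maps that depend on $(u,v,x_5)$, Eq.~\eqref{Eq:WM} reads
\begin{equation}\label{Eq:Null}
-\tfrac14\mc T(U)=U_{uv}-\tfrac3{4r}(U_v-U_u)-\tfrac14\p_5^2U+\Gamma(U)(U_u,U_v)-\tfrac14\Gamma(U)(\p_5U,\p_5U).
\end{equation}
In case (I) the approximate solution will not depend on $x_5$.

\subsection{Admissible waves}
For a radial function $\phi$ we put $q:=\phi_u\phi_v=-\frac14\p^\alpha\phi\,\p_\alpha\phi$. The constants $c_0\in(0,1)$ and $C_1,C_2,\dots$ in the next definition, and a constant $b\geq 4$, will be fixed in Proposition \ref{Prop:Step}.

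\begin{definition}
A radial function $\phi$ is \emph{$(A,L)$-admissible} at the point $p=(u_0,v_0)$ if the following holds. We have $c_0\leq r(p)/L\leq1/c_0$. On the set $\{u\geq u_0-c_0L,\ v\leq v_0+c_0L\}$ the function $\phi$ is smooth, solves $\Box\phi=0$, and satisfies
\[
|\p^k\phi|\leq C_kA^{1+(k-3)_+\vt/10}L^{-k},\qquad k\geq1.
\]
Finally, at $p$,
\begin{align*}
&\phi_v=0,\qquad |\phi_u|\geq c_0AL^{-1}&&\text{in case (I)},\\
&q\leq-c_0A^2L^{-2},\qquad q_u\geq c_0A^2L^{-3}&&\text{in case (II)}.
\end{align*}
\end{definition}

Until the end of Section \ref{Sec:Focus} we assume that $\phi$ is $(A,1)$-admissible at $p$ and that $A$ is large. In case (I) the wave equation gives $q_u=-\frac3{4r}\phi_u^2<0$ at $p$. Thus $|\phi_u(p)|\simeq A$ and $|q_u(p)|\simeq A^2$ in both cases. We set
\[
\delta=A^{-2+2\vt},\qquad\mu=A^{-2+4\vt},\qquad W=A^{\vt/2},\qquad A'=\mu\delta^{-3/2}=A^{1+\vt},
\]
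and define $\kappa,\ve>0$ and $\eta\geq0$ by
\begin{align*}
&\kappa^2\delta|q_u(p)|=1,\qquad\eta=0&&\text{in case (I)},\\
&\kappa^2\delta k_*q_u(p)=1,\qquad\eta^2=-4k_*q(p)&&\text{in case (II)},\\
&\ve^2\kappa|\phi_u(p)|r(p)^{3/2}=2\mu&&\text{in both cases}.
\end{align*}
Then $\kappa\simeq A^{-\vt}$ and $\ve\simeq A^{-3/2+5\vt/2}$. We introduce coordinates $(w,y,z)$ by
\[
u=u_0+\kappa w,\qquad v=v_0+\delta y,\qquad z=\eta x_5,
\]
and call $\mc Z:=\{|w|\leq W,\ 0\leq y\leq b\}$ the \emph{zone}. We write $\phi(w)$ and $q(w)$ for the values at $y=0$.

\subsection{The equations in the zone}
Let $D:=(A\kappa)^{-1}\p_w$. We consider families of smooth functions of $(w,y,z)$, indexed by the admissible waves. They are defined for $|w|\leq W$ and $y\leq b+1$, vanish for $y\leq0$, and are $2\pi$-periodic in $z$. In case (I) they do not depend on $z$. Such a family $f$ belongs to $\mc B$ if each derivative $\p_y^i\p_z^kD^lf$ is uniformly bounded. It belongs to $\mc S$ if $w^Jf\in\mc B$ for every $J$.

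We insert $U=(\phi+\mu\chi,\ve\psi)$ with $\chi\in\mc B$ and $\psi\in\mc S$ into Eq.~\eqref{Eq:Null} and multiply by $\kappa\delta$. After division by $\ve$ and $\mu$, respectively, the normal and tangential parts of $\mc T(U)=0$ become
\begin{align}
\psi_{wy}+M\psi&=A^{-\vt}\mc N^\perp(\psi,\chi),\label{Eq:Normal}\\
\mc L\chi&=\varsigma\, r(p)^{-3/2}\,\p_y\langle K(\phi(w))\psi,\psi\rangle+A^{-\vt}\mc N^\parallel(\psi,\chi).\label{Eq:Tang}
\end{align}
Here $\varsigma$ is the sign of $\phi_u(p)$ and, with $\nu:=\kappa\delta\eta^2/4$,
\[
M:=\kappa\delta\,q(w)K(\phi(w))-\nu\p_z^2,\qquad
\mc L\chi:=\chi_{wy}-\tfrac3{4r}(\kappa\chi_y-\delta\chi_w)-\nu\chi_{zz}.
\]
The displayed curvature terms come from $\Gamma^a_{00}\phi_w\phi_y$ and $\Gamma^0_{0a}\phi_w\ve\psi^a_y$, see \eqref{Eq:Gamma}.

To estimate the other terms we use
\[
\phi_w=O(A\kappa),\quad\phi_y=O(A\delta),\quad\p_w=A\kappa D,\quad\nu\lesssim\kappa^{-1},\quad\ve^2A\kappa\simeq\mu .
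\]
The first order terms in the normal equation carry a factor $O(\kappa)$. Freezing $\phi_u$ at $p$ in the tangential equation costs $O(\kappa\langle w\rangle)$. Replacing $K(\phi+\mu\chi)$ and $q$ by $K(\phi(w))$ and $q(w)$ costs $O(A\delta/\kappa)$. The remaining terms of the normal equation that are linear in $\psi$ contain derivatives of $\mu\chi$ and are $O(A\kappa\mu)$. Those of higher order in $\psi$ are $O(\ve A\kappa)$. The remaining terms of the tangential equation are $O(A\delta+\ve)$.

All these factors are $O(A^{-\vt}\langle w\rangle)$, also after applying $\p_y$ and $D$, and every term contains $\psi$ or one of its derivatives. Therefore $\mc N^\perp$ and $\mc N^\parallel$ map $\mc S\times\mc B$ to $\mc S$. Moreover, for $a\geq 0$, changing the arguments by an element of $A^{-a}(\mc S\times\mc B)$ changes the values by an element of $A^{-a}\mc S$.

\subsection{The model equation}
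Let $\tilde M$ be the operator $M$ with $K$ replaced by $\tilde K$. We use the notation
\[
If(y):=\int_0^yf,\qquad\|f\|_b^2:=\int_0^{b+1}e^{-y/b}|f(y)|^2\,dy ,
\]
with an additional average over $z$ in case (II). Fix $g_0\in C_c^\infty(0,1)$ with $g_0(\frac12)=1$. In case (I) let $e$ be a unit vector. In case (II) let $e$ be $\cos z$ times a unit eigenvector of $\bar K$ for $k_*$.

\begin{lemma}\label{Lem:Model}
There is a linear map that assigns to $f\in\mc S$ a solution $\psi\in\mc S$ of
\[
\psi_{wy}+\tilde M\psi=f
\]
with $\kappa\psi_w\in\mc S$. The solution $\psi^0$ of the homogeneous equation with $\psi^0|_{w=0}=g_0e$, vanishing for $y\leq0$, also satisfies $\psi^0,\kappa\psi^0_w\in\mc S$. Furthermore,
\begin{equation}\label{Eq:psi0}
\|\p_y^i\psi^0(w)\|_b\leq C_{i,J,b}\langle w\rangle^{-J},\qquad\|\psi^0(w)\|_b^2\leq C\min\{1,b/w^2\},
\end{equation}
where the constants depend only on $N$, $\gamma$ and the indicated parameters.
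\end{lemma}

\begin{proof}
We begin with a decay estimate. Let $M_0(w)$ be symmetric matrices with $M_0(w)\geq a(w)\geq0$ on an interval $[w_1,w_2]$, and let $\psi_w=-M_0I\psi$ with $\psi=0$ for $y\leq0$. An integration by parts gives
\[
\frac d{dw}\|\psi\|_b^2=-\int_0^{b+1}e^{-y/b}\,\p_y\langle M_0I\psi,I\psi\rangle\,dy\leq-\frac ab\|I\psi\|_b^2 .
\]
The derivatives $\p_y^i\psi$ solve the same equation. Hence the quantities $E_i:=\|\p_y^i\psi\|_b^2$ are nonincreasing and $E_{i+1}'\leq-aE_i/b$. Splitting $[w_1,w_2]$ into $J$ pieces on which $a$ has equal integral, we obtain
\begin{equation}\label{Eq:Decay}
\Big(\int_{w_1}^{w_2}a\Big)^JE_i(w_2)\leq(Jb)^JE_{i+J}(w_1).
\end{equation}
If $M_0\leq-a$, the same holds with the direction of $w$ reversed.

Next we determine the sign of $\tilde M$. Since $\kappa W=o(1)$, we have
\[
q(w)=q(p)+\kappa wq_u(p)(1+o(1)).
\]
In case (I) this gives $\tilde M=-w(1+o(1))\tilde K(\phi(w))$, which is $w$ times a uniformly positive matrix.

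In case (II), the operator $\tilde M$ acts on $e^{ilz}$ times an eigenvector of $\bar K$ with eigenvalue $k'$ as multiplication by
\[
\kappa\delta\big(k'q(w)-l^2k_*q(p)\big).
\]
For $|l|=1$ and $k'=k_*$ this equals $w(1+o(1))$. For all other pairs it has a fixed sign and modulus $\gtrsim\kappa^{-1}$, hence at least $1$. This follows from $k'\neq0$ if $l=0$, and from $k'<l^2k_*$ otherwise.

We now solve $\psi_w=-\tilde MI\psi+If$. On the part where $\tilde M$ is comparable to $w$, we solve from $w=0$ in both directions. On the modes with $\tilde M\geq1$ we solve forward from $w=-W$, and on those with $\tilde M\leq-1$ backward from $w=W$. The initial value is zero, except for $\psi^0$.

In each case \eqref{Eq:Decay} applies. It bounds the propagator from $w'$ to $w$ by $C_J\langle w-w'\rangle^{-J}$, with a loss of $J$-dependent finitely many $y$-derivatives and uniformly in $l$. Duhamel's formula gives rapid decay in $w$ of all $y$- and $z$-derivatives of $\psi$. The identity $\psi_w=I(f-\tilde M\psi)$ then bounds $\kappa\psi_w$ and, by induction, all $D$-derivatives. Finally, \eqref{Eq:psi0} is \eqref{Eq:Decay} with $a=c|w|$ for a structural $c$.
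\end{proof}

\subsection{Solution in the zone}
For $F\in\mc S$ independent of $z$, let $\chi_F$ be the solution of $\mc L\chi_F=F$ that vanishes for $y\leq0$ and at $w=-W$. The function $H=r^{3/2}\chi_F$ satisfies
\begin{equation}\label{Eq:Goursat}
H_{wy}+\frac{3\kappa\delta}{16r^2}H=r^{3/2}F .
\end{equation}
Integration in both variables and Gronwall's inequality show that $\chi_F\in\mc B$. Let $F^0$ be the mean in $z$ of the first term on the right-hand side of Eq.~\eqref{Eq:Tang}, evaluated at $\psi^0$.

\begin{lemma}\label{Lem:Zone}
There are $\psi,\chi^\flat,F\in\mc S$, vanishing near $|w|=W$ and with $F$ independent of $z$, such that $\psi$ and $\chi=\chi_F+\chi^\flat$ solve Eqs.~\eqref{Eq:Normal} and \eqref{Eq:Tang} up to errors in $A^{-J}\mc S$ for every $J$. Moreover, $F-F^0\in A^{-\vt}\mc S$ and
\begin{equation}\label{Eq:Fbound}
r(p)^{3/2}\sup_y\int|\p_y^iF|\,dw\leq C_{i,b}\,A^{(i-8)_+\vt/10}.
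\end{equation}
The constants $C_{i,b}$ are independent of $c_0$ and the $C_k$, and so \eqref{Eq:Fbound} holds for all $i$ as soon as $A$ exceeds a threshold that does not depend on $i$.
\end{lemma}

\begin{proof}
We first pass from $\tilde M$ to $M$. Put $\beta(w):=\delta\phi_v(w)B(\phi(w))=O(A\delta)$. By \eqref{Eq:Ksplit} we have $M-\tilde M=\beta_w-\delta(\p_w\phi_v)B$, and therefore
\[
(\p_w\p_y+M)(1-\beta I)\psi=(\p_w\p_y+\tilde M)\psi-\delta(\p_w\phi_v)B\psi-\beta\psi_w-M\beta I\psi .
\]
If $\psi,\kappa\psi_w\in\mc S$, the last three terms lie in $(A\delta/\kappa)\mc S\subset A^{-\vt}\mc S$. Thus Lemma \ref{Lem:Model} provides a right inverse of $\p_w\p_y+M$ on $\mc S$ up to errors in $A^{-\vt}\mc S$.

The operator $\mc L$ has such an inverse as well. On the mean in $z$ we use $F\mapsto\chi_F$. On the other Fourier modes we apply the proof of Lemma \ref{Lem:Model} with $-\nu\p_z^2\geq1$ in place of $\tilde M$, and regard the first order terms of $\mc L$ as errors.

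We start with $\psi=(1-\beta I)\psi^0$ and obtain $\chi$ by applying the inverse of $\mc L$ to the first term on the right of Eq.~\eqref{Eq:Tang}. Both errors then lie in $A^{-\vt}\mc S$. Suppose they lie in $A^{-i\vt}\mc S$. We correct $\psi$ by means of the first inverse, which improves the normal error by a factor $A^{-\vt}$ and keeps the tangential error in $A^{-i\vt}\mc S$. Then we correct $\chi$ by means of the second inverse, after which both errors lie in $A^{-(i+1)\vt}\mc S$.

We stop after $i(A)$ steps, where $i(A)\to\infty$ slowly enough that, in every seminorm, the sum of the corrections is $O(A^{-\vt})$ and the errors are $O(A^{-\infty})$. This gives $\psi$, $\chi^\flat$ and $F$.

Two modifications remain, each of size $O(A^{-\infty})$ in $\mc S$. First, we multiply $\psi$, $\chi^\flat$ and $F$ by a cutoff in $w/W$. Second, we convolve $F$ in $y$, at scale $A^{-\vt/10}$, with a Schwartz function supported in $[0,\infty)$ that has integral one and whose other moments vanish, see \cite{Ryc99} for its existence. For $i\leq8$ the bound \eqref{Eq:Fbound} follows from \eqref{Eq:psi0} once $A$ is large. For $i>8$ we put the additional derivatives on the kernel.
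\end{proof}

\subsection{Focusing of the emitted wave}\label{Sec:Focus}
Let $\Xi$ be the retarded radial solution of $\Box\Xi=-4\mu F/(\kappa\delta)$ in $\R^{1,4}$, considered on the past set $\{y\leq b+1\}$. It vanishes for $y\leq0$ and for $w\leq-W$, and it equals $\mu\chi_F$ in the zone. For $w\geq W$ it is a free wave. We define
\[
g(y):=\int_{-W}^W\int_0^yr^{3/2}F\,dy'\,dw,\qquad\rho:=r/\delta .
\]

\begin{lemma}\label{Lem:Focus}
For $w\geq W$ and $y\leq b$ we have
\begin{equation}\label{Eq:Xi}
|\p^k\Xi|\leq C_k'A'\delta^{-k}A^{(k-3)_+\vt/10},\qquad k\geq0 .
\end{equation}
If in addition $\rho\geq b+2$, then
\begin{equation}\label{Eq:Far}
\begin{gathered}
\Xi=A'\rho^{-3/2}\big(g+O(\rho^{-1})\big),\qquad
\delta\Xi_v=A'\rho^{-3/2}\big(g'+O(\rho^{-1})\big),\\
\delta\Xi_u=A'\rho^{-5/2}\big(\tfrac34g+O(\rho^{-1})\big).
\end{gathered}
\end{equation}
All constants here, and the bound for $\|g\|_{C^2}$, depend only on $N$, $\gamma$, $b$ and $k$.
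\end{lemma}

\begin{proof}
By Eq.~\eqref{Eq:Goursat}, the function $H=r^{3/2}\Xi$ satisfies
\[
H(u,y)=\mu\int_{-W}^{w}\int_0^yr^{3/2}F\,dy'dw'-\frac{3\delta}{16}\int_{-\infty}^u\int_0^y\frac H{r^2}\,dy'du' .
\]
For $u\leq v_0-2\delta$ we have $r\geq\delta$ in the domain of integration, and $\delta\int^ur^{-2}du'\leq2\delta/r$. Gronwall's inequality in $y$ and \eqref{Eq:Fbound} give $|\p_y^iH|\leq C\mu A^{(i-8)_+\vt/10}$. Inserting this bound into the integral equation for $w\geq W$ and $\rho\geq b+2$, we find
\[
H=\mu\big(g+O(\rho^{-1})\big),\qquad H_y=\mu\big(g'+O(\rho^{-1})\big),\qquad H_u=O(\mu\delta r^{-2}).
\]
This is \eqref{Eq:Far}. Derivatives in $u$ are obtained from the equation and cost at most $\delta^{-1}$ each, which proves \eqref{Eq:Xi} for $u\leq v_0-2\delta$.

The rest of the support lies in the domain of dependence of the ball $\{t=v_0-2\delta,\ y\leq b+1\}$, where the data have just been estimated. After rescaling by $\delta$, the standard energy estimates and Sobolev embedding give \eqref{Eq:Xi} there, with a loss of at most five derivatives.
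\end{proof}

\begin{proposition}\label{Prop:Step}
The constants $b$, $c_0$ and $C_k$ can be chosen structural and such that the following holds for all large $A$. The function $A(t^2+r^2/4)$ is $(A,1)$-admissible at some point. If $\phi$ is $(A,1)$-admissible at $p$, then $\phi+\Xi$ is $(A',\delta)$-admissible at a point $p'$ with $0<y(p')<b-2$.
\end{proposition}

\begin{proof}
We first show that $|g|$ rises and then falls. By Lemma \ref{Lem:Zone}, the function $\varsigma g$ equals the mean in $z$ of $\int\langle K(\phi(w))\psi^0,\psi^0\rangle\,dw$, up to $o(1)$. The contribution of $B'$ is $O(A^{-1}\kappa^{-2})$, as we see by writing $B'(\phi(w))=(\kappa\phi_u)^{-1}\p_wB(\phi(w))$ and integrating by parts. On the range of $\psi^0$ the matrix $\tilde K$ is uniformly definite. Hence, for a suitable sign,
\[
\pm g=G+o(1),\qquad c\int|\psi^0|^2\,dw\leq G(y)\leq C\int|\psi^0|^2\,dw ,
\]
where $|\psi^0|^2$ is averaged in $z$ and $c,C$ are structural.

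From $\psi^0_w=-\tilde MI\psi^0$ and $g_0(\frac12)=1$ we get $G(\frac12)\geq2c_1$, with a structural $c_1>0$ that does not depend on $b$. On the other hand, \eqref{Eq:psi0} gives $\int_0^bG\leq C\sqrt b$. We fix $b$ so large that $G(y_2)\leq c_1/4$ for some $y_2\in[1,b-2]$. For large $A$ we then have
\begin{equation}\label{Eq:Shape}
g(0)=0,\qquad\pm g(\tfrac12)\geq c_1,\qquad|g(y_2)|\leq c_1/3 .
\end{equation}

Put $\phi^*=\phi+\Xi$ and $q^*=\phi^*_u\phi^*_v$. Let $R$ be a large structural constant and define $u_*$ by $r(u_*,v_0)=R\delta$. Since $\delta^k|\p^k\phi|=o(A')$ for $k=1,2$, the contribution of $\phi$ is negligible in the following arguments.

In case (I) we consider the function
\[
y\mapsto\pm R^{3/2}A'^{-1}\big(\phi^*(u_*,y)-\phi^*(u_*,0)\big)=\pm g(y)+O(R^{-1})+o(1)
\]
on $[0,y_2]$. By \eqref{Eq:Shape} its maximum is attained at an interior point, and $\pm g\geq c_1/2$ there. We take this point as $p'$. Then $\phi^*_v=0$ at $p'$, and $|\phi^*_u|\geq cA'/\delta$ by \eqref{Eq:Far}.

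In case (II), \eqref{Eq:Shape} and the mean value theorem give $y_*\in(\frac12,y_2)$ with $\pm g(y_*)\geq c_1/2$ and $\pm g'(y_*)\leq-c_1/(2b)$. By \eqref{Eq:Far},
\[
q^*(u_*,y_*)\leq-c_2(A'/\delta)^2
\]
with a structural $c_2>0$. On the axis $r=0$ we have $\phi^*_u=\phi^*_v$ and so $q^*\geq0$. We follow the line $y=y_*$ from $u_*$ to the axis. By the mean value theorem it contains a point $p'$ with
\[
q^*\leq-\tfrac12c_2(A'/\delta)^2,\qquad q^*_u\geq cA'^2\delta^{-3}.
\]
The bound \eqref{Eq:Xi} for $k\leq 2$ shows that $r(p')\geq c\delta$.

The constants $c$ and $C_k'$ found so far are structural. The function $A(t^2+r^2/4)$ is a free wave. It satisfies the conditions at $p$ for $(t,r)=(-1,4)$ in case (I) and for $(t,r)=(0,4)$ in case (II). We now choose $c_0$ small enough and $C_k\geq2C_k'$ large enough for both this wave and $\phi^*$. The derivatives of $\phi$ use up at most half of the bound allowed for $\phi^*$, because $A\delta^k\leq A'/2$ for all $k\geq1$. Only the threshold for $A$ depends on these choices.
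\end{proof}

\subsection{The approximate solution}
We fix a large $A_0$ and start from $\Phi_0=A_0(t^2+r^2/4)$ and $L_0=1$. Suppose that $\Phi_j$ is $(A_j,L_j)$-admissible at $p_j=(u_j,v_j)$. After rescaling, the construction above gives a zone $\mc Z_j$, a coordinate $y_j$, and functions $\psi_j,\chi_j^\flat,\Xi_j$. By Proposition \ref{Prop:Step}, $\Phi_{j+1}:=\Phi_j+\Xi_j$ is $(A_{j+1},L_{j+1})$-admissible at a point $p_{j+1}$, where
\[
A_{j+1}=A_j^{1+\vt},\qquad L_{j+1}=\delta_jL_j,\qquad0<v_{j+1}-v_j<(b-2)L_{j+1}.
\]
We translate time so that $v_j\to0$. Then $-(b-1)L_{j+1}\leq v_j<0$, and $|t|\simeq L_j$ on $\mc Z_j$. We also set
\[
\ell_j:=L_jA_j^{-1-\vt},\qquad\Theta_j:=A_j/L_j ,
\]
so that $L_{j+1}\ll\ell_j\ll L_j$. For $j\geq1$ we have
\begin{equation}\label{Eq:Logs}
\log A_j\simeq\log\Theta_j\simeq|\log L_j|\simeq|\log\ell_j|\simeq|\log\ell_{j+1}| .
\end{equation}

Let $\omega$ be a smooth function with $\omega(y)=1$ for $y\leq b-\frac12$ and $\omega(y)=0$ for $y\geq b$. For $t<0$ we define
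\[
U_0:=(\Phi_0,0)+\sum_{j\geq0}\omega(y_j)\big(\Xi_j+\mu_j\chi^\flat_j,\ \ve_j\psi_j\big).
\]
The $j$-th term is supported in $\{|t|\lesssim L_j\}$, so the sum is locally finite. Its cutoff acts only where $v\geq L_{j+1}/2$, which for $t<0$ is away from the axis. Thus $U_0$ is smooth and independent of $x_n$. By Lemmas \ref{Lem:Zone} and \ref{Lem:Focus} and \eqref{Eq:Logs}, there is a constant $C$ such that
\begin{equation}\label{Eq:Poly}
|\p^kU_0|\lesssim_k|t|^{-Ck},\qquad k\geq1,
\end{equation}
for $-\frac12<t<0$ and $|X|<1$.

Consider the set
\begin{equation}\label{Eq:Good}
\{v\leq L_{j+1}/2,\ t\leq-\ell_j\}.
\end{equation}
On it only the terms with index $i\leq j$ are present, and their cutoffs equal one. Outside the zones, $U_0=(\Phi_{j+1},0)$ is an exact geodesic solution. In $\mc Z_i$ the map $U_0$ is the one from Lemma \ref{Lem:Zone}, so its error is $O(A_i^{-\infty})$. Let $f$ be the sum of these errors, each multiplied by $\omega(y_i)$. We also cut off $f$ to $|X|<1$, leaving it unchanged for $|X|<\frac12$. Near the tip we then have $\mc T(U_0)=f$ on all the sets \eqref{Eq:Good}, and
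\begin{equation}\label{Eq:Flat}
|\p^kf|\lesssim_{k,J}|t|^J\qquad\text{for all }k,J .
\end{equation}

\subsection{An estimate for the linearized operator}
Let
\[
\Omega(T,\la):=\{-T<t<0,\ |X|<\la-t\}.
\]
We write $\mc T'(U)$ for the linearization of $\mc T$ at $U$ and $\mc T'(U)^*$ for its formal adjoint.

\begin{proposition}\label{Prop:Adjoint}
There are constants $J_1,C$ and $T_1>0$ with the following property. Let $T\leq T_1$, $\ell_j\leq\tau\leq2\ell_j$, $\tau<T$, and $0<\la\leq L_{j+1}/2$. Suppose that $U$ is smooth and $|\p^k(U-U_0)|\leq|t|^{J_1}$ on $\Omega(T,\la)$ for $k\leq2$. Then
\begin{equation}\label{Eq:Adjoint}
\|Z\|_{H^1(t<-\tau)}\leq\ell_j^{-C}\|\mc T'(U)^*Z\|_{L^2(t<-\tau)}
\end{equation}
for all $Z\in C_c^\infty(\Omega(T,\la);\R^{1+m})$.
\end{proposition}

\begin{proof}
In this proof $\|\cdot\|$ is the space-time $L^2$ norm over $\{t<-\tau\}$, and $\|Z(t)\|$ is the $L^2$ norm at time $t$.

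The expression $\mc E(U):=h(U)\mc T(U)$ is the Euler--Lagrange expression of the wave maps action, so its linearization is formally symmetric. With $h=h(U_0)$, the operator
\[
P:=h^{-1/2}\mc E'(U_0)h^{-1/2}=h^{1/2}\mc T'(U_0)h^{-1/2}+O(|f|)
\]
is formally symmetric and has principal part $\Box$. Since $U_0$ does not depend on $x_n$, we have $P=\p_n^2+P_0$, where $P_0$ commutes with $x_n$ and $\p_n$. We will prove
\begin{equation}\label{Eq:Star}
\|Z\|_{H^1(t<-\tau)}\lesssim\Theta_j^{3/2}\|PZ\| .
\end{equation}

\emph{Step 1: the coefficients.} Let $V_i:=(\p^\alpha\Phi_i\,\p_\alpha\Phi_i)\operatorname{diag}(0,K(\Phi_i))$. By \eqref{Eq:Xi} we have $|\p\Phi_j|\lesssim\Theta_j$ and $|\p^2\Phi_j|\lesssim\Theta_j^2$, and hence
\[
|V_j|\lesssim\Theta_j^2,\qquad|\p_tV_j|\lesssim\Theta_j^3 .
\]
We write $P=\Box+V_j+\mc R$. We claim that for all $Z$ supported in $\{v<\la\}$ and all $t\in(-T,-\tau)$,
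\begin{equation}\label{Eq:Remainder}
\|\mc RZ(t)\|\leq\varrho(t)\|\p Z(t)\|,
\end{equation}
where $\int\varrho\,dt$ is as small as we like if $T_1$ is small.

Outside the zones $P=\Box+V_{j+1}$. So we have to estimate $P-\Box-V_{i+1}$ on $\mc Z_i$ for $i\leq j$, and $V_{j+1}-V_j$. These terms are supported where $v\geq v_i$ and $v\geq v_j$, respectively. Since $Z$ vanishes for $v\geq\la$, integration in $r$ gives
\begin{equation}\label{Eq:Hardy}
\|Z(t)\|_{L^2(v\geq v_i)}\lesssim L_{i+1}\|\p Z(t)\| .
\end{equation}

Consider $\mc Z_i$ in units where $L_i=1$, and drop the index $i$. There
\[
|\p^k(\ve\psi)|\lesssim\ve\delta^{-k},\qquad|\p^k(\mu\chi)|\lesssim\mu\delta^{-k},\qquad|\p U_0|\lesssim A,
\]
and $|\p^k(h-\mathrm{Id})|\lesssim\ve^2\delta^{-k}$ for $k\leq2$. We have
\[
\mc T'(U_0)Z=\Box Z+2\Gamma(\p^\alpha U_0,\p_\alpha Z)+(Z^a\p_a\Gamma)(\p^\alpha U_0,\p_\alpha U_0),
\]
with $a$ running over all target coordinates. By \eqref{Eq:Gamma}, the first order coefficients of $P-\Box-V_{i+1}$ are $O(\ve A)$ and its potential is $O(\ve A/\delta)$. In view of \eqref{Eq:Hardy}, this zone contributes $O(\ve A)=O(A_i^{-1/3})$ to $\int\varrho$.

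Next we use units where $L_j=1$ and drop the index $j$. On the support of $\Xi$ we have $r\simeq|t|\geq\ell=A^{-1-\vt}$. By Lemma \ref{Lem:Zone} and \eqref{Eq:Far},
\[
|\Xi|+\delta|\p\Xi|+\ell|\Xi_u|\lesssim\mu r^{-3/2}.
\]
It follows that
\[
\delta|V_{j+1}-V_j|\lesssim\delta\big(A^2|\Xi|+A|\p\Xi|+|\Xi_u\Xi_v|\big)\lesssim A\mu r^{-3/2}+\mu^2\ell^{-1}r^{-3}.
\]
The contribution to $\int\varrho$ is $O(A\mu\ell^{-1/2}+\mu^2\ell^{-3})=O(A_j^{-1/3})$. Only large indices occur when $T_1$ is small, so the claim follows.

\emph{Step 2: an energy inequality.} Let $Z$ be smooth and compactly supported in $\{t>-T,\ v<\la\}$. We have
\[
\frac d{dt}\Big(\|\p Z(t)\|^2-\langle V_jZ,Z\rangle\Big)=-2\langle Z_t,PZ-\mc RZ\rangle-\langle(\p_tV_j)Z,Z\rangle .
\]
Averaging over the preceding time interval of length $\epsilon/\Theta_j$ shows, for any $\epsilon\in(0,1)$ and $t\leq-\tau$, that
\[
\Theta_j^2\|Z(t)\|^2\lesssim\epsilon^{-1}\Theta_j^3\|Z\|^2+\epsilon^2\sup_{t'\leq-\tau}\|Z_t(t')\|^2 .
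\]
We integrate the identity, choose $\epsilon$ small and use \eqref{Eq:Remainder}. This gives
\begin{equation}\label{Eq:Energy}
\sup_{t\leq-\tau}\|\p Z(t)\|^2\lesssim\|PZ\|^2+\Theta_j^3\|Z\|^2 .
\end{equation}

\emph{Step 3: the virial identity.} Now let $Z\in C_c^\infty(\Omega(T,\la))$ and $E_*:=\|\p Z(-\tau)\|^2$. The operator $\mc M:=x_n\p_n+\frac12$ is antisymmetric and commutes with the symmetric operator $P_0$. Near $t=-\tau$ the operator $P$ has no first order terms. Therefore
\[
\int_{t<-\tau}\langle PZ,\mc MZ\rangle\,dt=-\|\p_nZ\|^2-\langle Z_t,\mc MZ\rangle\big|_{t=-\tau}.
\]
On the support of $Z$ we have $|x_n|\lesssim1$, and $|x_n|<2\tau$ at $t=-\tau$. Poincar\'e's inequality in $x_n$ yields
\begin{equation}\label{Eq:Virial}
\|Z\|^2\lesssim\|\p_nZ\|^2\lesssim\|PZ\|^2+\tau E_* .
\end{equation}

To control $E_*$ we apply \eqref{Eq:Energy} to $Z^\sharp:=Z(\cdot+4\tau\mathbf e_n)-Z$, where $\mathbf e_n$ is the last coordinate vector. At $t=-\tau$ the two terms have disjoint supports. Moreover, $\|PZ^\sharp\|\leq2\|PZ\|$ and $\|Z^\sharp\|\leq4\tau\|\p_nZ\|$. Together with \eqref{Eq:Virial} we obtain
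\[
\tau E_*\lesssim\tau\|PZ\|^2+(\Theta_j\tau)^3\|\p_nZ\|^2\lesssim\|PZ\|^2+(\Theta_j\tau)^3\,\tau E_* .
\]
Since $\Theta_j\tau\leq2A_j^{-\vt}$, the last term can be absorbed. Hence $\|Z\|\lesssim\|PZ\|$ by \eqref{Eq:Virial}, and \eqref{Eq:Energy} gives \eqref{Eq:Star}.

\emph{Step 4: perturbation.} By \eqref{Eq:Poly} and \eqref{Eq:Flat},
\[
\mc T'(U)^*=h^{1/2}(P+\mc R')h^{-1/2},
\]
where $\mc R'$ is a first order operator with coefficients $O(|t|^{J_1-C})$. We split $\{-T<t<-\tau\}$ into the slabs $\ell_i\leq|t|\leq\ell_{i-1}$ with $i\leq j$. On the $i$-th slab $\Theta_i\leq|t|^{-C}$ by \eqref{Eq:Logs}. We apply \eqref{Eq:Star} with index $i$ on that slab and sum. For $J_1$ large this gives $\|\mc R'Z\|\lesssim T\|PZ\|$. Thus \eqref{Eq:Star} holds for $P+\mc R'$ when $T_1$ is small. Conjugation by $h^{1/2}$ costs a power of $\ell_j^{-1}$, and \eqref{Eq:Adjoint} follows.
\end{proof}

Under the assumptions of Proposition \ref{Prop:Adjoint}, let $G\in H^{-1}(\R^{1+n})$ be supported in $\{t\leq-\tau-\la'\}$, where $0<\la'<1$. Inserting a cutoff in $t$, we find
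\[
|\langle G,Z\rangle|\lesssim\la'^{-1}\ell_j^{-C}\|G\|_{H^{-1}}\|\mc T'(U)^*Z\|_{L^2(t<-\tau)} .
\]
By the Hahn--Banach theorem there is $\xi\in L^2$, supported in $\overline{\Omega(T,\la)}\cap\{t\leq-\tau\}$, such that
\begin{equation}\label{Eq:Solve}
\mc T'(U)\xi=-G\quad\text{in }\Omega(T,\la),\qquad\|\xi\|_{L^2}\lesssim\la'^{-1}\ell_j^{-C}\|G\|_{H^{-1}} .
\end{equation}

\subsection{Removal of the error}
We put $\mc F(U):=\mc T(U)-\mc T(U_0)+f$. Inside the backward cone of the origin and near its tip, $\mc F(U)=\mc T(U)$.

\begin{proposition}\label{Prop:Exact}
For some $T>0$ there is a smooth solution $U$ of $\mc T(U)=0$ on $\mc C_T$ with $|\p^k(U-U_0)|\lesssim_{k,J}|t|^J$ for all $k$ and $J$.
\end{proposition}

\begin{proof}
\emph{Parameters.} For $i\geq i_0$, with $i_0$ large, let $\La_i=2^i$ and $\la_i=\La_i^{-1/20}$. Let $j(i)$ be the largest $j$ with $\ell_j^{-C'}\leq\La_i^{1/100}$. We choose $C'$ so large that the following holds for $j=j(i)$, see \eqref{Eq:Logs} and \eqref{Eq:Poly}:
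\begin{itemize}
\item $\la_i\leq L_{j+1}/2$;
\item the factor $\ell_j^{-C}$ in \eqref{Eq:Solve} is at most $\La_i^{1/100}$;
\item $|\p^kU_0|\lesssim_k\La_i^{k/100}$ for $k\geq1$ and $t\leq-\ell_j/2$.
\end{itemize}
By maximality and \eqref{Eq:Logs}, we also have $\La_i^{-1}\leq\ell_{j(i)}\leq\La_i^{-c}$ for some $c>0$. We set
\[
T:=2\ell_{j(i_0)},\qquad\Omega_i:=\Omega(T+\la_i,\la_i),\qquad\tau_i:=\ell_{j(i)}+\la_i,\qquad\la_i':=(\la_i-\la_{i+1})/10 .
\]
Let $\omega_i(t)$ be a cutoff at scale $\ell_{j(i)}$ that equals $1$ for $t\leq-5\ell_{j(i)}$ and $0$ for $t\geq-4\ell_{j(i)}$. By \eqref{Eq:Flat}, the function $(\omega_{i+1}-\omega_i)f$ is $O(\La_i^{-\infty})$ in every Sobolev norm.

Fix a Schwartz function on $\R^{1+n}$ whose Fourier transform takes values in $[0,1]$, has compact support, and equals one on the unit ball. We rescale it to frequency $\La_i$ and cut it off smoothly to the ball of radius $\la_i'$. Let $S_i$ be convolution with the result. The cutoff changes the kernel by $O(\La_i^{-\infty})$ in the Schwartz class. Hence
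\begin{equation}\label{Eq:Smooth}
\|1-S_i\|_{H^s\to H^s}\leq1+C\La_i^{-1},\qquad\|1-S_i\|_{H^{J-1}\to H^{-1}}\lesssim_J\La_i^{-J}.
\end{equation}

\emph{The iteration.} We construct smooth maps $U_i$ and functions $G_i\in C_c^\infty$ such that $U_i-U_0$ and $G_i$ are supported in $\{t\leq-\tau_i\}$ and
\begin{equation}\label{Eq:Invariant}
\mc F(U_i)=G_i+(1-\omega_i)f\quad\text{on }\Omega_i .
\end{equation}
Since $\omega_{i_0}=0$ on $\Omega_{i_0}$, we can start with $U_{i_0}=U_0$ and $G_{i_0}=0$.

Let $\epsilon_i:=\|G_i\|_{H^{-1}}$. Given $U_i$ and $G_i$, we apply \eqref{Eq:Solve} with $\tau=\tau_i-\la_i'$. This gives $\xi_i$ with $\mc T'(U_i)\xi_i=-G_i$ in $\Omega_i$ and $\|\xi_i\|_{L^2}\lesssim\La_i^{1/10}\epsilon_i$. We define
\begin{align*}
U_{i+1}&:=U_i+S_i\xi_i,\\
Q_i&:=\mc T(U_{i+1})-\mc T(U_i)-\mc T'(U_i)S_i\xi_i,\\
G_{i+1}&:=(1-S_i)G_i+[\mc T'(U_i),S_i]\xi_i+Q_i+(\omega_{i+1}-\omega_i)f .
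\end{align*}
The kernel of $S_i$ has radius $\la_i'$. Therefore $S_i\mc T'(U_i)\xi_i=-S_iG_i$ on $\Omega_{i+1}$, and both \eqref{Eq:Invariant} and the support condition pass to $i+1$.

\emph{Estimates.} We fix $J_0:=J_1+30$ and assume inductively that
\begin{equation}\label{Eq:Induction}
\epsilon_l\leq\La_l^{-J_0}\qquad\text{for }i_0\leq l\leq i .
\end{equation}
We have $|\p^kS_l\xi_l|\lesssim_k\La_l^{k+5}\epsilon_l$, and $S_l\xi_l$ vanishes for $|t|<\La_l^{-1}$. Summation shows that $U_i$ satisfies the hypothesis of Proposition \ref{Prop:Adjoint} if $i_0$ is large. It also shows that for $t\leq-\ell_{j(i)}/2$,
\[
|\p^kU_i|\lesssim_k\La_i^{e(k)},\qquad e(k):=\max\{k/100,\ k-10\},\qquad k\geq1 .
\]

Write $\mc T'(U_i)\xi=\Box\xi+\p_\alpha(a^\alpha\xi)+a'\xi$. Since $e$ is superadditive, each coefficient $a\in\{a^\alpha,a'\}$ satisfies
\[
|\p^ka|\lesssim_k\La_i^{e(k+2)}\leq\La_i^{k-1+1/10},\qquad k\geq1 .
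\]
The kernel of $[a,S_i]$ is that of $S_i$ multiplied by the difference of two values of $a$. Hence $\|[a,S_i]\|_{L^2\to H^s}\lesssim_s\La_i^{s-1+1/10}$ for integers $s\geq0$. The Leibniz rule gives $\|Q_i\|_{H^s}\lesssim_s\La_i^{s+10}\epsilon_i^2$. Together with \eqref{Eq:Induction} we obtain
\begin{equation}\label{Eq:New}
\big\|[\mc T'(U_i),S_i]\xi_i+Q_i\big\|_{H^s}\lesssim_s\La_i^{s+1/2}\epsilon_i,\qquad s=-1,0,1,\dots
\end{equation}

For an integer $J\geq1$ let $\mathsf X_i:=\|G_i\|_{H^{J-1}}$ and $\mathsf Y_i:=\La_i^J\epsilon_i$. By \eqref{Eq:Smooth} and \eqref{Eq:New},
\begin{equation}\label{Eq:Recursion}
\begin{aligned}
\mathsf X_{i+1}&\leq\mathsf X_i+C_J\La_i^{-1/2}(\mathsf X_i+\mathsf Y_i+1),\\
\mathsf Y_{i+1}&\leq C_J\mathsf X_i+C_J\La_i^{-1/2}(\mathsf Y_i+1),
\end{aligned}
\end{equation}
with $\mathsf X_{i_0}=\mathsf Y_{i_0}=0$ and constants independent of $i_0$.

We first take $J=J_0$, which we may assume to be an integer. Then \eqref{Eq:Recursion} gives $\mathsf Y_{i+1}\lesssim\La_{i_0}^{-1/2}$. This closes the induction \eqref{Eq:Induction} if $i_0$ is large. Consequently, \eqref{Eq:Recursion} holds for all $i$ and all $J$. As $\sum_i\La_i^{-1/2}<\infty$, it shows that $\mathsf X_i$ and $\mathsf Y_i$ are bounded for every $J$. In other words, $\epsilon_i=O(\La_i^{-\infty})$.

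It follows that $U:=U_0+\sum_iS_i\xi_i$ converges with all derivatives. At time $t$ only the terms with $\La_i\geq|t|^{-1}$ contribute, which gives the asserted bound for $U-U_0$. Finally, $G_i\to0$ in $H^{-1}$, and hence in every Sobolev norm by interpolation. Since $\mc C_T\subset\Omega_i$ for all $i$, Eq.~\eqref{Eq:Invariant} yields $\mc T(U)=0$ on $\mc C_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Main}]
Let $U$ be the solution from Proposition \ref{Prop:Exact}, composed with the Fermi coordinate map. Let $(t_j,X_j)$ be a point with $(u,v)=p_j$ and $x_5=\dots=x_n=0$. It lies in $\mc C_T$ for large $j$, because $v_j<0$ and $|t_j|\simeq L_j$. At this point $\p U_0=(\p\Phi_j,0)$, so that $|\p U|\gtrsim A_j/L_j$. By \eqref{Eq:Logs} this gives \eqref{Eq:Rate} for some $c>0$ and all large $j$.

Now let $d\geq n$. We extend $U$ as a constant in the additional variables. In Fermi coordinates we extend its data at $t=-T$ smoothly and multiply them by a cutoff that equals one on the ball of radius $T$ in $\R^d$. The chart is convex, so this defines smooth, compactly supported data with values in $N$. If their evolution remained smooth up to $t=0$, it would coincide with $U$ in the backward cone of the origin by finite speed of propagation. This contradicts \eqref{Eq:Rate}.
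\end{proof}

\appendix

\section{Proof of Proposition \ref{Prop:Generic}}\label{Sec:App}

\noindent Let $\mc G$ be the set of metrics that have a nondegenerate closed geodesic whose holonomy $O$ has simple complex eigenvalues and whose mean Jacobi operator is invertible. We show that $\mc G$ is open and dense.

By the implicit function theorem, a nondegenerate closed geodesic persists under small changes of the metric and depends continuously on it. So do $O$, the projections onto its simple eigenvalues, and the matrix $\bar K$ in \eqref{Def:Kbar}. Thus $\mc G$ is open.

For density we use two classical results. Every closed Riemannian manifold has a nonconstant closed geodesic \cite{Kli78}, and the metrics all of whose closed geodesics are nondegenerate are dense in the $C^\infty$ topology \cite{Ano82}. We may therefore start from a metric with a nondegenerate prime closed geodesic $\gamma$. It has finitely many self-intersections, so we can choose a short arc that the rest of $\gamma$ does not meet. Let $\zeta(s)\geq0$ be a bump function on this arc with integral one. The following two perturbations are written in Fermi coordinates and are cut off away from $\psi=0$.

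First we add $2\zeta(s)\langle\Sigma\psi,d\psi\rangle\,ds$ to the metric, where $\Sigma$ is a small antisymmetric matrix. The curve $\gamma$ remains a geodesic of unit speed, and its normal connection changes by $\zeta\Sigma\,ds$. The holonomy is thus multiplied by an arbitrary rotation close to the identity. Matrices with simple eigenvalues are dense in $\mathrm O(m)$, so we can arrange that $O$ has simple eigenvalues.

Next we add $-a\,\zeta(s)|\psi|^2ds^2$, in the Fermi coordinates of the new metric. This changes neither $\gamma$ nor $O$, and it adds $a\zeta\,\mathrm{Id}$ to $K$. Hence $\bar K$ is replaced by $\bar K+(a/s_0)\mathrm{Id}$, which is invertible for all small $a\neq0$. Both perturbations can be taken so small that $\gamma$ remains nondegenerate. The resulting metric belongs to $\mc G$. \qed

\end{document}
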